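\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\title{Embedding Bernoulli shifts on UHF algebras in flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bernoulli shift on the two-sided infinite tensor power of any UHF algebra of infinite type is the time-one map of a strongly continuous flow. In particular, every lattice translation of a quantum spin system on $\Z^N$ with $N\geq2$ embeds in a flow, whatever the spin. We also prove that the shift on the $\Z/d\Z$-invariant part of the $d$-level spin chain embeds in a flow.
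\end{abstract}

\section{Introduction}

Whether a given automorphism is the time-one map of a flow is a basic question about any dynamical system. For Bernoulli shifts of probability spaces, D. Ornstein \cite{O} answered it affirmatively. For tensor shifts on $C^*$-algebras it is the question of whether the translations of a quantum spin system can be interpolated continuously. In this paper we prove that the shift on $D^{\otimes\Z}$ embeds in a flow for every UHF algebra $D$ of infinite type (Theorem \ref{main}). This settles the question for each translation of a spin system of arbitrary spin on a lattice of dimension at least two (Corollary \ref{lattice}).

The shift of the fermion chain embeds in a quasi-free flow, as observed in \cite[Section 2.1]{GNVW} and \cite[Section 6]{RWW}. For spin systems, these papers give obstructions instead. D. Gross, V. Nesme, H. Vogts and R. F. Werner \cite{GNVW} showed that the shift of a spin chain is not a circuit of finite depth. D. Ranard, M. Walter and F. Witteveen \cite{RWW} showed that it is not a Hamiltonian evolution obeying a Lieb--Robinson bound. H. Moriya and H. Narnhofer \cite{MN} posed the problem of finding or excluding continuous extensions with no locality assumption, and proved that the quasi-free flow does not pass to the spin chain through the Jordan--Wigner transformation. Narnhofer \cite{N1} considered arbitrary spin and lattice dimension, and argued against extensions that can be locally approximated. We impose no such condition on our flows.

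Quasi-free flows live on the CAR algebra, so site dimensions with an odd prime factor require a different source of flows. We construct one on the fixed point algebra of the $d$-level chain under its on-site $\Z/d\Z$-symmetry, for every $d\geq3$ (Theorem \ref{paraflow}). A continuous shift on a related $d$-graded algebra was proposed in \cite{N2} by different considerations, which we do not use. Our main theorem does not cover a single chain with finite dimensional sites. In particular, for odd $d$ we do not know whether the shift of the full algebra $M_d^{\otimes\Z}$ embeds in a flow.

Let us recall some related work. By A. Kishimoto's theorem \cite{K}, the shift on a UHF algebra is cocycle conjugate to a product type automorphism, and the latter embeds in a flow. Our problem concerns conjugacy, so inner perturbations are not allowed. We work instead with solutions of the Yang--Baxter equation, namely those of C. N. Yang \cite{Y} and of V. A. Fateev and A. B. Zamolodchikov \cite{FZ}. It is well known in the theory of integrable systems that the boost operator translates the spectral parameter of the transfer matrix \cite{T,SW,Th}. We use this fact to prove that sequential Yang--Baxter circuits converge in the point-norm topology. Convergence of this kind is called forgetfulness in \cite{KW} and is related to the asymptotic completeness of \cite{KM}. For the Heisenberg chain, locality of the associated conserved charges in the Hilbert--Schmidt norm was studied in \cite{IMP}.

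The plan of the paper is the following. Section 2 fixes notation and contains two lemmas of a standard kind. In Section 3, we prove convergence of Yang--Baxter circuits (Lemma \ref{boost}) and deduce a criterion for a shift to embed in a flow (Theorem \ref{criterion}). In Section 4, the criterion is verified for the $\Z/d\Z$-invariant algebras (Theorem \ref{paraflow}). In Section 5, we show that a tensor product of infinitely many spin chains absorbs such an algebra up to conjugacy (Theorem \ref{absorb}), and derive the main theorem.

\section{Preliminaries}

All $C^*$-algebras are unital and separable, and tensor products are minimal. We equip $\Aut(A)$ with the point-norm topology. A flow on $A$ is a continuous homomorphism $\alpha:\R\to\Aut(A)$. An automorphism $\rho$ embeds in a flow if $\rho=\alpha_1$ for some flow $\alpha$. This property passes to powers and to countable tensor products. We write $(A,\rho)\cong(A',\rho')$ if there is an isomorphism $\psi:A\to A'$ with $\psi\rho=\rho'\psi$. A UHF algebra $D\neq\C$ is of infinite type if $D\cong D\otimes D$.

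The shift on $D^{\otimes\Z}$ is denoted by $\sigma$. The copy of $y\in D$ at the site $j$ is written $y_j$, so that $\sigma(y_j)=y_{j+1}$.

Fix $d\geq2$ and put $\omega=e^{2\pi i/d}$. Let $X,Z\in M_d$ be unitaries with $X^d=Z^d=1$ and $ZX=\omega XZ$. We set
\[
S=M_d^{\otimes\Z},\qquad \theta=\bigotimes_{j\in\Z}\Ad Z_j,\qquad E=S^\theta.
\]
For $I\subset\Z$, the subalgebra of $S$ belonging to the sites in $I$ is denoted by $S_I$. The algebra $E$ is generated by the unitaries
\[
u_{2j}=Z_j,\qquad u_{2j+1}=X_j^*X_{j+1}\qquad(j\in\Z).
\]
They satisfy
\begin{equation}\label{para}
u_j^d=1,\qquad u_{j+1}u_j=\omega u_ju_{j+1},\qquad [u_j,u_k]=0\quad(|j-k|\geq2).
\end{equation}
The ordered monomials $\prod_ju_j^{n_j}$ with $0\leq n_j<d$ are linearly independent. Hence $E$ is the universal $C^*$-algebra for \eqref{para}, and $u_j\mapsto u_{j+1}$ defines an automorphism of $E$ whose square is $\sigma|E$. We call it the half shift, and we call $E$ the parafermion algebra.

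Grouping the sites in pairs identifies $(S,\sigma^2)$ with $(S\otimes S,\sigma\otimes\sigma)$, and $\theta$ with $\theta\otimes\theta$. Since $Z\otimes Z$ is unitarily equivalent to $Z\otimes1$, an on-site change of basis gives
\begin{equation}\label{pairing}
(E,\sigma^2)\cong(E\otimes S,\sigma\otimes\sigma).
\end{equation}

\begin{df}
A \emph{chain} is a triple $(B,\rho,B_0)$ consisting of a $C^*$-algebra $B$, an automorphism $\rho$ and a finite dimensional unital subalgebra $B_0$, such that the algebras $B_j=\rho^j(B_0)$ generate $B$ and $[B_j,B_k]=0$ for $|j-k|\geq2$. An element is \emph{local} if it lies in the $*$-algebra generated by the $B_j$.
\end{df}

The next lemma is the Lieb--Robinson argument \cite{LR} for couplings of linear growth; compare \cite{TWW}. We include a proof because we need time dependent boundary terms.

\begin{lem}\label{LR}
Let $(B,\rho,B_0)$ be a chain and let $C,T>0$. For $N\in\N$, let $H^N(t)=\sum_jg_j^N(t)$ be a finite sum of continuous self-adjoint functions $g_j^N:[-T,T]\to B_j$ with $\|g_j^N(t)\|\leq C(1+|j|)$. Suppose that for each $j$ we have $g_j^N=g_j$ for all large $N$. Define unitaries $V_N(t)$ by $V_N'=iH^NV_N$ and $V_N(0)=1$. Then $\Ad V_N(t)$ converges in $\Aut(B)$. The limit is continuous in $t$ and depends only on $(g_j)_j$.
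\end{lem}
\begin{proof}
Put $\gamma^N_{t,s}=\Ad(V_N(t)V_N(s)^*)$. Let $x$ be a contraction in the algebra generated by $B_{-r},\dots,B_r$. Fix $N$ and $s$, and set
\[
f_j(t)=\sup\{\|[b,\gamma^N_{t,s}(x)]\|\mid b\in B_j,\ \|b\|\leq1\}.
\]
Then $f_j\leq2$, and $f_j(s)=0$ for $|j|\geq r+2$. An element $b\in B_j$ commutes with $g_l^N$ for $|l-j|\geq2$. These terms therefore contribute only a norm preserving part to the differential equation for $[b,\gamma^N_{t,s}(x)]$, and we obtain
\[
f_j(t)\leq f_j(s)+2\sum_{|l-j|\leq1}C(1+|l|)\left|\int_s^tf_l(u)\,du\right|.
\]
Let $|j|\geq2r+3$, and iterate this inequality $k=|j|-r-1$ times. All the indices $l$ that occur satisfy $1+|l|\leq4k$, so
\[
f_j(t)\leq\frac{2(24Ck|t-s|)^k}{k!}\leq2(24eC|t-s|)^k.
\]
Thus $f_j(t)\leq2^{r+2-|j|}$ whenever $|t-s|\leq\delta$, where $\delta=(48eC)^{-1}$ does not depend on $x$.

Suppose that $J\geq2r+2$ and that $g_j^N=g_j^{N'}$ for $|j|\leq J$. For $|t-s|\leq\delta$, Duhamel's formula gives
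\[
\|\gamma^{N'}_{t,s}(x)-\gamma^N_{t,s}(x)\|\leq2C\delta\sum_{|j|>J}(1+|j|)2^{r+2-|j|}.
\]
Hence $\gamma^N_{t,s}$ and its inverse $\gamma^N_{s,t}$ converge pointwise, uniformly for $|t-s|\leq\delta$. The same estimate shows that the limit depends only on $(g_j)_j$. For general $t$, write $\gamma^N_{t,0}$ as a product of finitely many such automorphisms.
\end{proof}

We shall also need an equivariant form of Elliott's one-sided intertwining; compare \cite[Proposition 2.3.5]{R}.

\begin{lem}\label{intertwine}
Let $\rho\in\Aut(A)$, and let $B\subset A$ be a unital subalgebra with $\rho(B)=B$. Suppose that for every $x\in A$, every finite set $F\subset B$ and every $\ep>0$ there is $\Theta\in\Aut(A)$ commuting with $\rho$ such that
\[
\dist(\Theta(x),B)<\ep,\qquad \|\Theta(b)-b\|<\ep\quad(b\in F).
\]
Then $(B,\rho|B)\cong(A,\rho)$.
\end{lem}
\begin{proof}
Let $(b_n)_n$ be dense in $B$. Let $(x_n)_n$ list a dense subset of $A$, with each element repeated infinitely often. Put $\Psi_0=\id$ and $F_0=\emptyset$. Given $\Psi_{n-1}$ and $F_{n-1}$, choose $\Theta$ for $x=\Psi_{n-1}^{-1}(x_n)$, $F=F_{n-1}$ and $\ep=2^{-n}$. Take $c_n\in B$ with $\|\Theta(x)-c_n\|<2^{-n}$, and set
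\[
\Psi_n=\Psi_{n-1}\Theta^{-1},\qquad F_n=F_{n-1}\cup\{b_n,c_n\}.
\]
Then $\|\Psi_n(c_n)-x_n\|<2^{-n}$, and $\|\Psi_n(b)-\Psi_{n-1}(b)\|<2^{-n}$ for $b\in F_{n-1}$. Therefore $\Psi_n|B$ converges pointwise to an isometric homomorphism $\psi:B\to A$ with $\psi\rho=\rho\psi$. It is surjective, because $\|\psi(c_n)-x_n\|\leq2^{1-n}$.
\end{proof}

\section{Yang--Baxter circuits}

Throughout this section $(B,\rho,B_0)$ is a chain. We show that a unitary solution of the Yang--Baxter equation gives a commuting family of conjugates of $\rho$ (Lemma \ref{boost}). When this family tends to the identity fast enough, it produces a flow (Theorem \ref{criterion}).

\begin{df}
A \emph{Yang--Baxter family} is a smooth map $R$ from $\R$ to the unitary group of $B_0$, with mutually commuting values and $R(0)=1$, such that the unitaries $R_j(\lambda)=\rho^j(R(\lambda))$ satisfy
\begin{equation}\label{YB}
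R_0(\lambda)R_1(\lambda+\mu)R_0(\mu)=R_1(\mu)R_0(\lambda+\mu)R_1(\lambda)
\qquad(\lambda,\mu\in\R).
\end{equation}
\end{df}

Given such a family, we put
\[
k_j(\lambda)=-iR_j'(\lambda)R_j(\lambda)^*,\qquad h_j=k_j(0),\qquad
U_{m,n}(\lambda)=R_n(\lambda)R_{n-1}(\lambda)\cdots R_m(\lambda).
\]
The element $k_j(\lambda)\in B_j$ is self-adjoint and commutes with $R_j(\lambda)$. By Lemma \ref{LR}, the formulas
\[
\beta_\lambda=\lim_{N\to\infty}\Ad\exp\Bigl(i\lambda\sum_{j=-N}^Njh_j\Bigr),\qquad
\beta^+_\lambda=\lim_{N\to\infty}\Ad\exp\Bigl(i\lambda\sum_{j=1}^Njh_j\Bigr)
\]
define flows on $B$. For local $x$, passing to the limit in the integrated equation of motion gives
\begin{equation}\label{derivative}
\frac{d}{d\lambda}\beta^+_\lambda(x)=\beta^+_\lambda\Bigl(\sum_{j\geq1}ij[h_j,x]\Bigr).
\end{equation}

\begin{lem}\label{boost}
Let $\lambda\in\R$.
\begin{enumerate}
\item As $m\to-\infty$ and $n\to\infty$, $\Ad U_{m,n}(\lambda)$ converges to $\tau_\lambda=\beta_\lambda\rho\beta_{-\lambda}\rho^{-1}$.
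\item If $x$ lies in the algebra generated by the $B_j$ with $j\leq0$, then $\Ad U_{1,n}(\lambda)(x)$ converges to $\beta_\lambda^+(x)$ as $n\to\infty$.
\item The automorphisms $\rho_\lambda=\tau_\lambda\rho=\beta_\lambda\rho\beta_{-\lambda}$, $\lambda\in\R$, commute with each other.
\end{enumerate}
\end{lem}
\begin{proof}
Differentiate \eqref{YB} in $\lambda$ at $\lambda=0$, and rename $\mu$ as $\lambda$. This gives Sutherland's relation \cite{Su}
\begin{equation}\label{Suth}
(h_j+k_{j+1})R_{j+1}R_j=R_{j+1}R_j(k_j+h_{j+1}),
\end{equation}
where we omit the argument $\lambda$. Write $U=U_{m,n}$ and
\[
D_j=R_n\cdots R_{j+1}k_jR_j\cdots R_m.
\]
Then $-iU'=\sum_{j=m}^nD_j$, $D_n=k_nU$ and $D_m=Uk_m$. The element $h_j$ commutes with $R_l$ for $l\geq j+2$, and $h_{j+1}$ commutes with $R_l$ for $l\leq j-1$. So \eqref{Suth} yields
\[
h_jU-Uh_{j+1}=D_j-D_{j+1}\qquad(m\leq j<n).
\]
Multiplying by $j$ and summing, we get
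\[
\sum_{j=m}^{n-1}j(h_jU-Uh_{j+1})=\sum_{j=m}^nD_j+(m-1)D_m-nD_n.
\]
In other words $U'=iHU-iUK$, where
\[
H(\lambda)=\sum_{j=m}^{n-1}jh_j+nk_n(\lambda),\qquad
K(\lambda)=(m-1)k_m(\lambda)+\sum_{j=m+1}^n(j-1)h_j.
\]
Hence $U=VW^*$, where $V'=iHV$, $W'=iKW$ and $V(0)=W(0)=1$.

Lemma \ref{LR} applies to $H$ and $K$ on every bounded interval. As $m\to-\infty$ and $n\to\infty$, it gives $\Ad V(\lambda)\to\beta_\lambda$ and $\Ad W(\lambda)\to\rho\beta_\lambda\rho^{-1}$. This proves (1).

If $m=1$, then $K$ involves only the $B_j$ with $j\geq2$. Thus $W$ commutes with the element $x$ in (2), while $\Ad V(\lambda)\to\beta_\lambda^+$. This proves (2).

Finally, $\rho(U_{m,n})=U_{m+1,n+1}$, so $\tau_\lambda$ commutes with $\rho$ by (1). Hence $\rho_{\lambda-\mu}$ commutes with $\rho_0=\rho$. Conjugating by $\beta_\mu$, we obtain (3).
\end{proof}

The following lemma turns a rectifiable path of commuting automorphisms into a flow. The automorphism $\alpha_t$ is obtained by using a fraction $t$ of each small piece of the path.

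\begin{lem}\label{straighten}
Let $v\in B$ be an element whose translates under $\rho$ generate $B$. Let $(\rho_\lambda)_{\lambda\geq0}$ be a continuous path of mutually commuting automorphisms with $\rho_0=\rho$. Suppose that $p(\lambda)=\rho_\lambda(v)$ is continuously differentiable, that $p(\lambda)\to v$ as $\lambda\to\infty$, and that $\|p'(\lambda)\|\leq Ce^{-\lambda}$. Then $\rho$ embeds in a flow.
\end{lem}
\begin{proof}
Let $G\subset\Aut(B)$ be the closed abelian group generated by the $\rho_\lambda$. Every element of $G$ commutes with $\rho$. Therefore
\[
\Delta(\gamma,\gamma')=\|\gamma(v)-\gamma'(v)\|
\]
is a metric on $G$ which induces the point-norm topology. It is invariant, since $G$ is abelian. It is also complete: if $(\gamma_n)_n$ is Cauchy, then so is $(\gamma_n^{-1})_n$, and the two pointwise limits are inverse to each other.

For $0\leq a\leq b<\infty$, put $g([a,b))=\rho_a\rho_b^{-1}$. Extend $g$ multiplicatively to finite disjoint unions $I$ of such intervals. Then
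\begin{equation}\label{tail}
\Delta(g(I),\id)\leq C\int_Ie^{-\lambda}\,d\lambda.
\end{equation}
By completeness, $g$ extends to locally finite unions, and \eqref{tail} remains valid. Since $\rho_b\to\id$, we have $g([0,\infty))=\rho$.

We claim that there are numbers $\eta_N\to0$ with the following property. If two locally finite unions $I,J$ meet each cell $[k/N,(k+1)/N)$ in sets of the same measure, then
\begin{equation}\label{cells}
\Delta(g(I),g(J))\leq\eta_N.
\end{equation}
Indeed, fix $L\in\N$ and $\ep>0$. We have
\[
g([a,b))(v)-v=-\int_a^b\rho_b^{-1}(p'(s))\,ds,
\]
and $(b,s)\mapsto\rho_b^{-1}(p'(s))$ is uniformly continuous on $[0,L]^2$. So for all large $N$, any two intervals $I_0,J_0$ of the same length $l$ in a common cell of $[0,L)$ satisfy $\Delta(g(I_0),g(J_0))\leq\ep l$. Inside each cell, $I$ and $J$ can be cut into finitely many pairs of intervals of equal length. Using invariance of $\Delta$, and using \eqref{tail} on $[L,\infty)$, we get
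\[
\Delta(g(I),g(J))\leq\ep L+2Ce^{-L}.
\]
This proves the claim.

For $t\in[0,1]$, let
\[
I_{N,t}=\bigcup_{k\geq0}\Bigl[\frac kN,\frac{k+t}N\Bigr).
\]
By \eqref{cells}, the limit $\alpha_t=\lim_ng(I_{2^n,t})$ exists in $G$. If $s+t\leq1$, then $I_{N,s+t}\setminus I_{N,s}$ and $I_{N,t}$ have the same measure in each cell. Hence $\alpha_{s+t}=\alpha_s\alpha_t$. Moreover $\alpha_1=\rho$, and \eqref{tail} gives $\Delta(\alpha_t,\id)\leq Ct$.

Define $\alpha_{n+t}=\rho^n\alpha_t$ for $n\in\Z$ and $t\in[0,1]$. If $s,t\in[0,1]$ and $s+t>1$, then
\[
\alpha_s\alpha_t=\alpha_s\alpha_{1-s}\alpha_{s+t-1}=\rho\alpha_{s+t-1}=\alpha_{s+t}.
\]
Thus $\alpha$ is a homomorphism from $\R$ to $G$. It is continuous at $0$, and so it is a flow.
\end{proof}

\begin{thm}\label{criterion}
Let $R$ be a Yang--Baxter family on $(B,\rho,B_0)$. Suppose that $B_0$ is generated by an element $v_0$, and put $v_j=\rho^j(v_0)$. If the function
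\[
w(\lambda)=\Ad(R_0(\lambda)R_{-1}(\lambda))(v_0)-v_{-1}
\]
satisfies $\|w(\lambda)\|+\|w'(\lambda)\|=O(e^{-\lambda})$ as $\lambda\to\infty$, then $\rho$ embeds in a flow.
\end{thm}
\begin{proof}
The element $v_0$ commutes with $R_j$ for $j\leq-2$, and $v_{-1}$ is fixed by $\beta^+$. By Lemma \ref{boost} (1) and (2),
\[
\rho_\lambda(v_{-1})=\tau_\lambda(v_0)=\beta_\lambda^+(v_{-1}+w(\lambda))=v_{-1}+\beta_\lambda^+(w(\lambda)).
\]
The smooth function $w$ takes its values in a finite dimensional subspace of the algebra generated by $B_{-1}$ and $B_0$. This algebra commutes with $h_j$ for $j\geq2$. So \eqref{derivative} gives
\[
\frac{d}{d\lambda}\rho_\lambda(v_{-1})=\beta_\lambda^+\bigl(i[h_1,w(\lambda)]+w'(\lambda)\bigr).
\]
This is continuous in $\lambda$ and has norm $O(e^{-\lambda})$. Also $\rho_\lambda(v_{-1})\to v_{-1}$. In view of Lemma \ref{boost} (3), we can apply Lemma \ref{straighten} with $v=v_{-1}$.
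\end{proof}

\section{Flows on parafermion algebras}

In this section we show that the half shift $\rho$ of $E$ embeds in a flow (Theorem \ref{paraflow}). We assume that $d\geq3$. For $d=2$, the algebra $E$ is the even part of the CAR algebra and the result is the quasi-free construction mentioned in the introduction.

Put $\zeta=-e^{\pi i/d}$ and $v_j=\zeta u_j$. Then $(E,\rho,C^*(v_0))$ is a chain. The spectrum of $v_j$ is
\[
\Sigma=\{x\in\T\mid(-x)^d=-1\},
\]
which does not contain $-1$. For $t\geq0$ and $x\in\Sigma$, the numbers $1+tx$ and $t+x$ are nonzero and have the same modulus. Moreover
\[
\prod_{x\in\Sigma}(1+tx)=1+t^d=\prod_{x\in\Sigma}(t+x).
\]
Hence there is a unique function $W_t:\Sigma\to\T$ such that
\begin{equation}\label{W}
W_t(\zeta)=1,\qquad W_t(\omega x)=\frac{1+tx}{t+x}\,W_t(x).
\end{equation}
It is rational in $t$, has no poles in $[0,\infty)$, and satisfies $W_1=1$.

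These are the Fateev--Zamolodchikov weights \cite{FZ}, in the operator form of \cite{FV}. Part (1) of the next lemma is their star-triangle relation. We give a proof in our normalization.

\begin{lem}\label{star}
Let $a=v_1$ and $b=v_0$.
\begin{enumerate}
\item $W_s(a)W_{st}(b)W_t(a)=W_t(b)W_{st}(a)W_s(b)$ for all $s,t>0$.
\item $\Ad(W_0(a)W_0(b))(a)=b$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $ab=\omega ba$ and $C^*(a,b)\cong M_d$. Put $c=ba$. From $aW_t(b)=W_t(\omega b)a$, $W_t(a)b=bW_t(\omega a)$ and \eqref{W}, we obtain
\begin{equation}\label{linear}
\Ad W_t(b)(a+tc)=ta+c,\qquad \Ad W_t(a)(tb+c)=b+tc.
\end{equation}
Setting $t=0$ proves (2).

Let $L$ and $L'$ be the left and right sides of (1), and let $y=a+stb+sc$. By \eqref{linear}, the three factors of $L$, starting from the right, act on $y$ by
\[
y\ \mapsto\ a+sb+stc\ \mapsto\ sta+sb+c\ \mapsto\ sta+b+sc.
\]
The three factors of $L'$ act by
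\[
y\ \mapsto\ sa+stb+c\ \mapsto\ sa+b+stc\ \mapsto\ sta+b+sc.
\]
Thus the unitary $L'^*L$ commutes with $y$, and hence also with $y^*$.

For $t=0$ and $s=1/2$, we have $y=(1+sb)a$ and
\[
yy^*=1+s^2+s(b+b^*),\qquad y^*y=1+s^2+s(\bar\omega b+\omega b^*).
\]
Since $\omega^2\neq1$, the unital $*$-algebra generated by $y$ contains $b$, and then it contains $a$. Generating $M_d$ is an open condition. Therefore $L'^*L$ is a scalar for $(s,t)$ in some open disc in $(0,\infty)^2$.

The matrices $a$ and $b$ are unitarily equivalent in $M_d$, so $\det L=\det L'$. The scalar is thus a $d$-th root of unity, and it is constant on the disc. By real analyticity, $L'^*L$ is constant on $(0,\infty)^2$. Its value at $s=t=1$ is $1$.
\end{proof}

\begin{thm}\label{paraflow}
The half shift of $E$ embeds in a flow. Consequently, so do the automorphisms $\sigma$ of $E$ and $\sigma\otimes\sigma$ of $E\otimes S$.
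\end{thm}
\begin{proof}
By Lemma \ref{star} (1), $R(\lambda)=W_{e^{-\lambda}}(v_0)$ is a Yang--Baxter family. The function $w$ of Theorem \ref{criterion} is a smooth function of $t=e^{-\lambda}$ on $[0,1]$. By Lemma \ref{star} (2), it vanishes at $t=0$. Hence $w$ and $dw/d\lambda=-t\,dw/dt$ are both $O(e^{-\lambda})$, and Theorem \ref{criterion} applies. The second assertion follows from $\sigma|E=\rho^2$ and \eqref{pairing}.
\end{proof}

\begin{rem}
The criterion also applies to the shift of the $C^*$-algebra generated by the Jones projections $(e_j)_{j\in\Z}$ of index $4\cos^2\gamma$, where $\gamma=\pi/n$ and $n\geq4$. Take $v_0=e_0$ and the Temperley--Lieb solution of \eqref{YB} (see \cite{Ba}),
\[
R(\lambda)=1-e_0+\frac{\sin(\gamma+i\lambda)}{\sin(\gamma-i\lambda)}\,e_0.
\]
It is a smooth function of $e^{-2\lambda}\in[0,1]$. The limits $R_j(\infty)=1-e_j-e^{-2i\gamma}e_j$ satisfy the braid relation, which gives $w(\infty)=0$. So this shift embeds in a flow as well.
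\end{rem}

\section{An absorption theorem}

In this section we prove that the tensor product of infinitely many copies of $(S,\sigma)$ absorbs $(E,\sigma)$ (Theorem \ref{absorb}). Together with Theorem \ref{paraflow}, this yields Theorem \ref{main}.

Let $d\geq2$, and let $P_j\in S_{\{j,j+1\}}$ be the unitary that exchanges the sites $j$ and $j+1$. Yang's solution \cite{Y}
\[
R_j(\lambda)=\frac{1+i\lambda P_j}{\sqrt{1+\lambda^2}}
\]
is a Yang--Baxter family on the chain $(S,\sigma,S_{\{0,1\}})$. It commutes with $g_jg_{j+1}$ for every unitary $g\in M_d$, and it satisfies $R_j(\lambda)^*=R_j(-\lambda)$. Since $\|R_j(\lambda)-iP_j\|\leq\sqrt2/\lambda$ for $\lambda\geq1$, we also have
\begin{equation}\label{nearflip}
\|\Ad R_j(\lambda)-\Ad P_j\|\leq3/\lambda\qquad(\lambda\geq1).
\end{equation}

\begin{lem}\label{forget}
For each $\lambda\in\R$ there are numbers $\ep_n\to0$ with the following property. For all unitaries $g^{(j)}\in S_{\{j\}}$ and every contraction $y\in S_{\{1\}}$,
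\[
\dist\Bigl(\Ad\bigl(R_n(\lambda)g^{(n)}\cdots R_1(\lambda)g^{(1)}\bigr)(y),\ S_{[1,n]}\Bigr)\leq\ep_n.
\]
\end{lem}
\begin{proof}
Write $U_n=R_n\cdots R_1$ and $U_0=1$. Put
\[
\ep_n=\sup\{\|\Ad U_n(y)-\Ad U_{n-1}(y)\|\mid y\in S_{\{1\}},\ \|y\|\leq1\}.
\]
Since $S_{\{1\}}$ is finite dimensional and contained in $S_{\{0,1\}}$, Lemma \ref{boost} (2) gives $\ep_n\to0$.

For a unitary $g\in M_d$ we have $R_ng_n=g_ng_{n+1}R_ng_{n+1}^*$, and $g_{n+1}^*$ commutes with $U_{n-1}$. By induction on $n$, it follows that
\[
R_ng^{(n)}\cdots R_1g^{(1)}=GU_nG'.
\]
Here $G$ is a product of one-site unitaries on the sites $1,\dots,n+1$, and $G'$ is such a product on the sites $2,\dots,n+1$. As $G'$ commutes with $y$, the element in question equals $\Ad(GU_n)(y)$. It is within $\ep_n$ of $\Ad(GU_{n-1})(y)$, which belongs to $S_{[1,n]}$.
\end{proof}

In the next lemma, a second chain is used to cancel the $\theta$-charge of $X_0$, while the elements of $E$ hardly move.

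\begin{lem}\label{transfer}
There are automorphisms $\Theta_\lambda$ of $S\otimes S$, $\lambda\geq1$, commuting with $\sigma\otimes\sigma$, such that
\[
\Theta_\lambda(X_0\otimes1)\in E\otimes S,\qquad
\lim_{\lambda\to\infty}\Theta_\lambda(x\otimes1)=x\otimes1\quad(x\in E).
\]
\end{lem}
\begin{proof}
For $x\in S$, we write $x$ for $x\otimes1$ and $\tilde x$ for $1\otimes x$. Let $p^{(k)}\in M_d$ be the spectral projection of $Z$ for the eigenvalue $\omega^k$. Put
\[
C_j=\sum_{k=0}^{d-1}p^{(k)}_j\tilde Z_j^k,\qquad Q_j=\tilde R_j(\lambda)C_j,\qquad Q_{m,n}=Q_nQ_{n-1}\cdots Q_m.
\]
Then $\Ad C_j(X_j)=X_j\tilde Z_j$, and every $Z_l$ commutes with every $Q_j$.

We first show that $\Ad Q_{m,n}$ converges in $\Aut(S\otimes S)$ as $m\to-\infty$ and $n\to\infty$. Let $y\in S_{\{1\}}$ be a contraction. On each joint eigenspace of $Z_1,\dots,Z_n$, the unitary $C_j$ acts as a one-site unitary of the second chain. We apply Lemma \ref{forget} on each eigenspace. It shows that $\Ad Q_{1,n}(\tilde y)$ is within $\ep_n$ of $S_{[1,n]}\otimes S_{[1,n]}$. This algebra commutes with $Q_j$ for $j>n$. Hence $(\Ad Q_{1,n}(\tilde y))_n$ is a Cauchy sequence. The same holds with any other site in place of $1$.

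Now let $x\in S_{[-r,r]}\otimes S_{[-r,r]}$. For $m\leq-r-1$, the element $\Ad Q_{m,r}(x)$ does not depend on $m$. It is a finite sum of products $x'\tilde y$, where $y\in S_{\{r+1\}}$ and $x'$ commutes with all $Q_j$ for $j>r$. So $\Ad Q_{m,n}(x)$ converges.

For the inverses, we write
\[
Q_{m,n}^*=C_m^*\,(\tilde R_m^*C_{m+1}^*)\cdots(\tilde R_{n-1}^*C_n^*)\,\tilde R_n^*.
\]
The reflection $j\mapsto-j$ of the sites turns the middle product into a circuit of the same form as $Q_{m,n}$, with $\lambda$ replaced by $-\lambda$ and $C_j$ by $C_j^*$. The preceding argument applies to that circuit. Also, $\Ad C_m^*$ and $\Ad\tilde R_n^*$ tend to the identity. Thus $\Ad Q_{m,n}^*$ converges pointwise too, and
\[
\Phi_\lambda=\lim_{m\to-\infty,\ n\to\infty}\Ad Q_{m,n}
\]
is an automorphism. It commutes with $\sigma\otimes\sigma$, because this shift sends $Q_{m,n}$ to $Q_{m+1,n+1}$.

Next we compute $\Phi_\lambda$ on generators. Let
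\[
z_j=\lim_{n\to\infty}\Ad Q_{j,n}(\tilde Z_j)=\lim_{n\to\infty}\Ad(Q_{j+1,n}\tilde R_j)(\tilde Z_j).
\]
This unitary commutes with $X_l$ for $l\leq j$, and we have
\[
\Phi_\lambda(Z_j)=Z_j,\qquad \Phi_\lambda(X_j)=X_jz_j.
\]
By \eqref{nearflip}, $\|z_0-z_1\|\leq\|\Ad\tilde R_0(\tilde Z_0)-\tilde Z_1\|\leq3/\lambda$. Since $z_1$ commutes with $X_0$ and $X_1$, it follows that
\[
\|\Phi_\lambda(X_0^*X_1)-X_0^*X_1\|=\|z_0^*X_0^*X_1z_1-X_0^*X_1\|\leq3/\lambda.
\]
The element $\tilde X_0$ commutes with $C_{-1}$ and with $Q_j$ for $j\leq-2$, while $\tilde X_{-1}$ commutes with $Q_j$ for $j\geq0$. So \eqref{nearflip} also gives
\[
\|\Phi_\lambda(\tilde X_0)-\tilde X_{-1}\|\leq3/\lambda.
\]
Put $\Psi_\lambda=(\id\otimes\sigma)\Phi_\lambda$. We conclude that
\begin{equation}\label{almostfixed}
\Psi_\lambda(Z_0\tilde X_0)\to Z_0\tilde X_0,\qquad \Psi_\lambda(X_0^*X_1)\to X_0^*X_1\qquad(\lambda\to\infty).
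\end{equation}

Consider the on-site automorphism $\Pi=\bigotimes_j\Ad(Z_j\tilde X_j)$. It satisfies
\[
\Pi(X_j)=\omega X_j,\qquad \Pi(\tilde Z_j)=\bar\omega\tilde Z_j,\qquad \Pi(Q_j)=Z_j^*Q_j.
\]
The $Z_l$ commute with $\tilde Z_0$ and with all the $Q_j$, so $\Pi(z_0)=\bar\omega z_0$. Hence $\Phi_\lambda(X_0)$ is fixed by $\Pi$. Since $\id\otimes\sigma$ commutes with $\Pi$, the same is true of $\Psi_\lambda(X_0)$.

Finally, let $q^{(k)}\in M_d$ be the spectral projection of $X$ for $\omega^k$, and set
\[
\kappa=\bigotimes_j\Ad\Bigl(\sum_{k=0}^{d-1}X_j^k\,\tilde q^{(k)}_j\Bigr).
\]
Then $\kappa(X_j)=X_j$ and $\kappa(Z_j\tilde X_j)=Z_j$, so that $\kappa\Pi\kappa^{-1}=\theta\otimes\id$. Define $\Theta_\lambda=\kappa\Psi_\lambda\kappa^{-1}$. It commutes with $\sigma\otimes\sigma$. The element $\Theta_\lambda(X_0)$ is fixed by $\theta\otimes\id$, and therefore lies in $E\otimes S$. By \eqref{almostfixed}, $\Theta_\lambda(Z_0)\to Z_0$ and $\Theta_\lambda(X_0^*X_1)\to X_0^*X_1$. The translates of these two elements generate $E$, and the lemma follows.
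\end{proof}

\begin{thm}\label{absorb}
Let $(A,\sigma_A)$ be the tensor product of countably infinitely many copies of $(S,\sigma)$. Then
\[
(A,\sigma_A)\cong(E\otimes A,\sigma\otimes\sigma_A).
\]
\end{thm}
\begin{proof}
Write $A=\bigotimes_{k\geq1}S^{(k)}$, and let $B=E^{(1)}\otimes\bigotimes_{k\geq2}S^{(k)}$. Clearly $(B,\sigma_A|B)\cong(E\otimes A,\sigma\otimes\sigma_A)$. So it suffices to verify the hypothesis of Lemma \ref{intertwine} for $B\subset A$.

Let $x\in A$ and a finite set $F\subset B$ be given. After an arbitrarily small perturbation, we may assume that for some $K$,
\[
x\in S^{(1)}\otimes\dots\otimes S^{(K)},\qquad
F\subset B_K=E^{(1)}\otimes S^{(2)}\otimes\dots\otimes S^{(K)}.
\]
Decomposing $x$ into eigenvectors for the action of $\theta$ on the first factor, we can write
\[
x=\sum_{l=0}^{d-1}x_l\,(X_0^{(1)})^l,\qquad x_l\in B_K.
\]
Let $\Theta_\lambda$ of Lemma \ref{transfer} act on $S^{(1)}\otimes S^{(K+1)}$, and extend it by the identity on the other factors. The extension commutes with $\sigma_A$, tends pointwise to the identity on $B_K$, and sends $X_0^{(1)}$ into $B$. Hence
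\[
\dist(\Theta_\lambda(x),B)\leq\sum_{l=0}^{d-1}\|\Theta_\lambda(x_l)-x_l\|\to0,
\]
and $\Theta_\lambda(b)\to b$ for $b\in F$.
\end{proof}

We can now prove our main theorem.

\begin{thm}\label{main}
Let $D$ be a UHF algebra of infinite type. There is a flow $\alpha$ on $D^{\otimes\Z}$ such that $\alpha_1$ is the shift.
\end{thm}
\begin{proof}
First let $D=M_d^{\otimes\N}$ with $d\geq3$. Then $(D^{\otimes\Z},\sigma)$ is conjugate to the system $(A,\sigma_A)$ of Theorem \ref{absorb}. Regrouping tensor factors and applying that theorem, we get isomorphisms
\[
A\cong A^{\otimes\N}\cong(E\otimes A)^{\otimes\N}\cong E^{\otimes\N}\otimes S^{\otimes\N}\cong(E\otimes S)^{\otimes\N},
\]
each of which intertwines the tensor products of the shifts. By Theorem \ref{paraflow}, the shift of $E\otimes S$ embeds in a flow. Hence so does $\sigma_A$.

In general, $D$ is a finite or countable tensor product of algebras $M_p^{\otimes\N}$ with $p$ prime. Since $M_2^{\otimes\N}\cong M_4^{\otimes\N}$, the first case applies to every factor. The tensor product of the resulting flows has the required property.
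\end{proof}

\begin{cor}\label{lattice}
Let $N\geq2$, $d\geq2$ and $g\in\Z^N$. The translation by $g$ of $\bigotimes_{\Z^N}M_d$ is the time-one map of a flow.
\end{cor}
\begin{proof}
We may assume that $g\neq0$. Then $\Z^N$ is the disjoint union of infinitely many cosets of $\Z g\cong\Z$. So the translation is conjugate to the shift on $(M_d^{\otimes\N})^{\otimes\Z}$, and Theorem \ref{main} applies.
\end{proof}

A flow $\alpha$ on $A$ is called asymptotically abelian if $\|[\alpha_t(x),y]\|\to0$ as $|t|\to\infty$ for all $x,y\in A$.

\begin{cor}
A UHF algebra $D\neq\C$ admits an asymptotically abelian flow if and only if it is of infinite type.
\end{cor}
\begin{proof}
If $D$ is of infinite type, then $D\cong D^{\otimes\Z}$. Let $\alpha$ be the flow of Theorem \ref{main}. We have $\alpha_{n+s}=\sigma^n\alpha_s$, and $\{\alpha_s(x)\mid s\in[0,1]\}$ is compact for each $x$. Since the shift is asymptotically abelian, so is $\alpha$; compare \cite[Section 4]{MN}.

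Conversely, let $\alpha$ be an asymptotically abelian flow on $D$, and let $M_k\subset D$ be a unital matrix subalgebra. For large $t$, the matrix units of $\alpha_t(M_k)$ almost commute with $M_k$. By the stability of matrix units, the relative commutant of $M_k$ contains a unital copy of $M_k$. Thus $M_{k^2}$ embeds unitally in $D$ whenever $M_k$ does, which means that $D$ is of infinite type.
\end{proof}

\begin{rem}
For a single chain $S=M_d^{\otimes\Z}$, Lemma \ref{boost} and \eqref{nearflip} show that $\rho_\lambda=\beta_\lambda\sigma\beta_{-\lambda}$ tends to the identity as $\lambda\to\infty$. So for every $d$, the shift is joined to the identity by a continuous path of mutually commuting, translation invariant automorphisms. However, the estimate in the proof of Theorem \ref{criterion} bounds the speed of this path only by $O(1/\lambda)$, which is not integrable, and so the method of Lemma \ref{straighten} does not apply.
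\end{rem}

\begin{thebibliography}{99}
\bibitem{Ba} R. J. Baxter, \textit{Exactly solved models in statistical mechanics}, Academic Press, London, 1982.
\bibitem{FV} L. Faddeev and A. Yu. Volkov, \textit{Abelian current algebra and the Virasoro algebra on the lattice}, Phys. Lett. B 315 (1993), 311--318.
\bibitem{FZ} V. A. Fateev and A. B. Zamolodchikov, \textit{Self-dual solutions of the star-triangle relations in $Z_N$-models}, Phys. Lett. A 92 (1982), 37--39.
\bibitem{GNVW} D. Gross, V. Nesme, H. Vogts and R. F. Werner, \textit{Index theory of one dimensional quantum walks and cellular automata}, Comm. Math. Phys. 310 (2012), 419--454.
\bibitem{IMP} E. Ilievski, M. Medenjak and T. Prosen, \textit{Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain}, Phys. Rev. Lett. 115 (2015), 120601.
\bibitem{K} A. Kishimoto, \textit{The Rohlin property for automorphisms of UHF algebras}, J. Reine Angew. Math. 465 (1995), 183--196.
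\bibitem{KW} D. Kretschmann and R. F. Werner, \textit{Quantum channels with memory}, Phys. Rev. A 72 (2005), 062323.
\bibitem{KM} B. K\"ummerer and H. Maassen, \textit{A scattering theory for Markov chains}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 3 (2000), 161--176.
\bibitem{LR} E. H. Lieb and D. W. Robinson, \textit{The finite group velocity of quantum spin systems}, Comm. Math. Phys. 28 (1972), 251--257.
\bibitem{MN} H. Moriya and H. Narnhofer, \textit{Continuous extension of the discrete shift translations on one-dimensional quantum lattice systems}, arXiv:2405.01001.
\bibitem{N1} H. Narnhofer, \textit{Asymptotics for automorphisms of quantum systems on the lattice}, arXiv:2405.19696.
\bibitem{N2} H. Narnhofer, \textit{D-grading and quasifree evolution}, arXiv:2505.16437.
\bibitem{O} D. S. Ornstein, \textit{Imbedding Bernoulli shifts in flows}, in: Contributions to ergodic theory and probability, Lecture Notes in Math. 160, Springer, 1970, 178--218.
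\bibitem{RWW} D. Ranard, M. Walter and F. Witteveen, \textit{A converse to Lieb--Robinson bounds in one dimension using index theory}, Ann. Henri Poincar\'e 23 (2022), 3905--3979.
\bibitem{R} M. R\o rdam, \textit{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.
\bibitem{SW} K. Sogo and M. Wadati, \textit{Boost operator and its application to quantum Gelfand--Levitan equation for Heisenberg--Ising chain with spin one-half}, Progr. Theoret. Phys. 69 (1983), 431--450.
\bibitem{Su} B. Sutherland, \textit{Two-dimensional hydrogen bonded crystals without the ice rule}, J. Math. Phys. 11 (1970), 3183--3186.
\bibitem{T} M. G. Tetel'man, \textit{Lorentz group for two-dimensional integrable lattice systems}, Sov. Phys. JETP 55 (1982), 306--310.
\bibitem{TWW} S. Teufel, M. Wesle and T. Wessel, \textit{Dynamics generated by spatially growing derivations on quasi-local algebras}, preprint.
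\bibitem{Th} H. B. Thacker, \textit{Corner transfer matrices and Lorentz invariance on a lattice}, Physica D 18 (1986), 348--359.
\bibitem{Y} C. N. Yang, \textit{Some exact results for the many-body problem in one dimension with repulsive delta-function interaction}, Phys. Rev. Lett. 19 (1967), 1312--1315.
\end{thebibliography}

\end{document}
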